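# A mass gap on tori implies confinement in lattice gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce the area-law conjecture of lattice Yang–Mills theory to the mass-gap conjecture, in its periodic and locally uniform form. For every compact gauge group and every dimension, exponential decay of the plaquette–plaquette correlation on tori, uniformly for couplings in $[0,\beta]$, implies Wilson's area law at $\beta$ for every irreducible representation that is nontrivial on the centre. We also prove a criterion at a single coupling: one inequality between two untwisted torus partition functions gives an explicit positive string tension. The proof adapts the linking-number argument of Buchholz, Ciolli, Ruzzi and Vasselli to centre flux.

## 1. Introduction

### 1.1 The problem and previous results

Four-dimensional lattice gauge theory with group $SU(2)$ or $SU(3)$ is expected to have two properties at every coupling. The first is a *mass gap*: plaquette correlations decay exponentially [C1, Problem 5.1]. The second is *confinement*: Wilson loops obey an area law [C1, Problem 4.1].

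Both are known at strong coupling [OS, SZZ, CNS], and the gap is known for certain anisotropic couplings [Sh]. For $U(1)$ in three dimensions the area law holds at all couplings [GM, To]. We address the question whether the first conjecture implies the second. The best general results have been the following.

* Durhuus and Fröhlich [DF] derive the area law from exponential decay in slabs of height one, uniformly over all boundary fields.
* Chatterjee [C2, Theorem 2.4] derives it from exponential decay for all local functions in all cubes, up to the boundary and under *arbitrary* boundary conditions. He notes that it is unclear whether the mass-gap conjecture includes so strong a statement.
* Tomboulis and Yaffe [TY] (see also [BS, K]) bound Wilson loops by the weight of 't Hooft's electric flux [tH]. Their bound gives an area law if this weight is $e^{-\sigma\ell^2}$ on tori of cross-section $\ell\times\ell$. A gap directly suggests only a weight $e^{-m\ell}$, which yields no string tension.

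### 1.2 Results

Let $G$ be a compact metrizable group and $d\ge2$. An *action* is a continuous class function $s:G\to\mathbb R$ with $s(g^{-1})=s(g)$. Wilson's action is $s=\beta\operatorname{Re}\operatorname{tr}$.

All tori $\Lambda=\prod_i\mathbb Z/L_i$ have even sides $L_i\ge4$. Put
$$Z(\Lambda)=\int\exp\Big(\sum_p s(U_p)\Big)\prod_e dU_e ,$$
where $dU_e$ is normalized Haar measure and $U_p$ is the holonomy around the plaquette $p$. Write $\langle\cdot\rangle_\Lambda$ for the expectation, and $Z(L)$ when $\Lambda$ is the cubic torus of side $L$.

An irreducible unitary representation $\pi$ is *charged* if it is nontrivial on the centre of $G$. For an $R\times S$ rectangle $\gamma$ put $W_{R,S}=\operatorname{tr}\pi(U_\gamma)/\dim\pi$.

**Definition.** The action is *gapped and confining*, with constants $m,\sigma>0$, if the following hold.

1. The measures on cubic tori converge to a measure $\mu$, which is the only translation-invariant Gibbs measure on $\mathbb Z^d$.
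2. $|\operatorname{Cov}_\mu(O,O')|\le\|O\|_\infty\|O'\|_\infty e^{-mt}$ for local observables separated by a coordinate slab of width $t$.
3. $|\mu(W_{R,S})|\le e^{-\sigma RS}$ for every charged $\pi$ and every rectangle.

Let $\mathcal T_L$ be the set of tori with all sides in $\{L,2L\}$. For a real class function $h$ put
$$\Gamma_L(s;h)=\max\big\{|\operatorname{Cov}_\Lambda(h(U_p),h(U_q))|:\ \Lambda\in\mathcal T_L,\ \operatorname{dist}(p,q)\ge L/4\big\}.$$

**Theorem 1.** Let $(s_t)_{0\le t\le1}$ be a path of actions, $C^1$ in the supremum norm, with $s_0=0$. Suppose that for one $L\in\{8,12,16,\dots\}$,
$$L^d\int_0^1\Gamma_L(s_t;\dot s_t)^{1/2}\,dt\le2^{-23d}.$$
Then $s_1$ is gapped and confining.

Taking $s_t=t\beta\operatorname{Re}\operatorname{tr}$ gives the reduction announced above.

**Corollary.** For Wilson's action, suppose there are $C,c>0$ such that
$$|\operatorname{Cov}_{\Lambda,\beta'}(\operatorname{Re}\operatorname{tr}U_p,\operatorname{Re}\operatorname{tr}U_q)|\le Ce^{-c\operatorname{dist}(p,q)}$$
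for all $\beta'\in[0,\beta]$, all large $L$ and all $\Lambda\in\mathcal T_L$. Then the theory at $\beta$ is gapped and confining. Uniform decay $o(\operatorname{dist}^{-2d})$ already suffices.

Plaquette clustering at $\beta$ alone cannot suffice: $\mathbb Z_2$ gauge theory at weak coupling in $d\ge3$ clusters but does not confine [Se]. General paths are allowed in Theorem 1 so that one can go around bulk transitions.

The next two theorems concern a single coupling. Define
$$\delta(L)=2^d\log Z(L)-\log Z(2L).$$

**Theorem 2.** Let $0<\varepsilon\le2^{-20d}$. If $\delta(L)\le\varepsilon$ for one even $L\ge4$, then the action is gapped and confining, with
$$m=\frac{2\log(1/\varepsilon)}{5L},\qquad\sigma=\frac{\log(1/\varepsilon)}{5L^2}.$$

By (2.2) and (2.3) below, the hypothesis holds whenever $\operatorname{Tr}e^{-L(\mathsf H-E_0)}\to1$ on the tori in $\mathcal T_L$, where $\mathsf H$ is the transfer-matrix Hamiltonian and $E_0$ its lowest eigenvalue. This is the thermodynamic form of a mass gap above a unique vacuum.

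The constants do not depend on $G$ or $s$. So if the criterion holds at a fixed physical length along a continuum limit, the string tension stays bounded below in physical units.

For $\Lambda\in\mathcal T_L$ with $L_i=L$, let $U,V$ be the configurations on the slices $x_i=0$ and $x_i=L/2$. Let $V'$ be a copy of $V$ independent of $U$, and put
$$b_L=\max_{\Lambda,i}\ \sup_{|X|\le1}|\mathbb EX(U,V)-\mathbb EX(U,V')|.$$
If $H$ is a closed subgroup of the centre, then $H^{d-1}$ acts on a slice. Its $j$-th factor multiplies all edges from $x_j=0$ to $x_j=1$. Define $b_L^H$ by restricting to *neutral* $X$, meaning those invariant under this action on $U$ and on $V$ separately.

**Theorem 3.** Let $L\to\infty$ through multiples of $4$. Each of the following conditions implies that the action is gapped and confining.

* **(a)** $\liminf b_L=0$.
* **(b)** $G$ is a Lie group, $s$ is smooth, the centre contains a circle $H=\{z(t):t\in\mathbb R/2\pi\mathbb Z\}$, and
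$$\liminf\big(b_L^H+L^{2d-4}\,\Gamma_L(s;J)\big)=0,\qquad J(g)=\tfrac{d}{dt}s(z(t)g)\big|_{t=0}.$$
* **(c)** Chatterjee's hypothesis [C2, Definition 2.3] holds.

We show that (c) implies (a). Thus (a) contains Chatterjee's area law for translation-invariant states. Part (b) applies to $U(N)$ and assumes nothing about charged observables.

**What is not proved.** We do not prove the mass gap itself. The Corollary assumes it on tori and locally uniformly in the coupling, whereas [C1] states it in infinite volume at each coupling. We make no claim about Gibbs states that break translation invariance.

### 1.3 Method and credit

Buchholz, Ciolli, Ruzzi and Vasselli [BCRV] study commutators of fluxes of closed two-forms. They first show that these commutators are invariant under homologous deformations, and hence equal a central element times a linking number. They then insert the spectral resolution and show that massive states cannot contribute.

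We follow the same two steps, with 't Hooft's centre twist [tH] as the closed flux. Its linking phase with a charged Wilson loop is always nontrivial. A gap makes the flux trivial, so the expectation of the loop must become small.

Two ingredients are new:

* A recursion on elongated tori improves the flux weight from $e^{-m\ell}$ to $e^{-\sigma\ell^2}$ (Section 5).
* A differential inequality controls $\delta(L)$ by the plaquette two-point function (Section 7).

Lemma 5 is a version of the Tomboulis–Yaffe inequality. Lemma 6, and the gap it yields, are the purity-doubling argument of [OAI], extended to all dimensions by Grover [G]. For related uniqueness arguments see [BK, Ta]. We prove the versions we need.

## 2. Transfer operators

Fix a direction $i$ and all sides other than $L_i$. For a configuration $U$ on a slice perpendicular to $i$, let $A(U)$ be the action of the plaquettes in that slice. The transfer operator has kernel
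$$T(U,V)=e^{(A(U)+A(V))/2}\int\exp\Big(\sum_{e=(x,y)}s(U_eg_yV_e^{-1}g_x^{-1})\Big)\prod_xdg_x .$$
This kernel is continuous, strictly positive and symmetric. So $T$ is self-adjoint and Hilbert–Schmidt. By the Perron–Frobenius theorem, its top eigenvalue $\lambda_0=\|T\|$ is simple and has a positive eigenfunction. Moreover $Z(\Lambda)=\sum_j\lambda_j^{L_i}$.

Since $L_i$ is even, $Z^{1/L_i}$ is the $\ell^{L_i}$ norm of the eigenvalues. Hence
$$\varphi(\Lambda):=|\Lambda|^{-1}\log Z(\Lambda)\quad\text{is nonincreasing in each side.}\tag{2.1}$$
Put $f=\inf\varphi$, which is finite and is the limit along cubic tori. Put $F(\Lambda)=\log Z(\Lambda)-f|\Lambda|\ge0$.

Let $\Lambda^{(i)}$ be $\Lambda$ with its $i$-th side doubled. Define
$$w_j=\frac{\lambda_j^{L_i}}{Z(\Lambda)},\qquad r_i(\Lambda)=\sum_{j\ge1}\Big(\frac{\lambda_j}{\lambda_0}\Big)^{L_i}=\frac1{w_0}-1,$$
$$D_i(\Lambda)=2\log Z(\Lambda)-\log Z(\Lambda^{(i)})=-\log\sum_jw_j^2 .$$
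From $w_0^2\le\sum w_j^2\le w_0$ and $F\ge0$ we get
$$\log(1+r_i)\le D_i\le2\log(1+r_i),\qquad D_i\le2F.\tag{2.2}$$
When only the $i$-th side $n$ varies, we write $r(n)$. This function is nonincreasing, and $r(an)\le r(n)^a$ for integers $a\ge1$.

Let $\Xi_i\in\mathcal T_L$ have its first $i$ sides equal to $2L$ and the others equal to $L$. Telescoping gives
$$\delta(L)=\sum_{i=1}^d2^{d-i}D_i(\Xi_{i-1}).\tag{2.3}$$

Finally, suppose a real observable $O$ depends only on the slab $0\le x_i\le a$. Inserting it in the integral for $T^a$ defines a kernel $\widehat O$ with $|\widehat O(U,V)|\le\|O\|_\infty T^a(U,V)$. Therefore
$$\|\widehat O\|\le\|O\|_\infty\lambda_0^a,\qquad\langle O\rangle_\Lambda=\operatorname{Tr}(\widehat O\,T^{L_i-a})/Z(\Lambda).\tag{2.4}$$

## 3. Closed flux and linking

Let $H$ be a closed subgroup of the centre. Until Section 8 it is the whole centre.

Project $\Lambda$ onto its first two coordinates, and call the unit squares of this two-torus *cells*. For a cell $c$, let $\Sigma_c$ be the set of $(1,2)$-plaquettes above it. This is a closed $(d-2)$-surface of the dual lattice. For $z\in H$ define
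$$\tau_z(c)=\exp\sum_{p\in\Sigma_c}\big(s(zU_p)-s(U_p)\big),\qquad P_c=\int_H\tau_z(c)\,dz,\qquad Q_c=1-P_c .$$
The twisted partition function and the *flux weight* are
$$Z_z=Z\,\langle\tau_z(c)\rangle,\qquad u(\Lambda)=\langle Q_c\rangle=\int_H(1-Z_z/Z)\,dz .$$

Let $W$ be a rectangular Wilson loop in a $(1,2)$-plane. By Schur's lemma, $\pi(z)=\chi(z)I$ for a character $\chi$ of $H$. We also allow $W=1$, regarded as a loop with no cells inside.

For a family $\mathbf z=(z_c)$ put $\tau_{\mathbf z}=\prod_c\tau_{z_c}(c)$. Let $z_{\rm in}$ be the product of the $z_c$ over the cells inside the loop, which are those for which $\Sigma_c$ links the loop. Let $z_{\rm tot}$ be the product over all cells.

**Lemma 4 (homology invariance).** The quantity $\chi(z_{\rm in})\langle W\tau_{\mathbf z}\rangle$ depends on $\mathbf z$ only through $z_{\rm tot}$.

*Proof.* Suppose $z'_{\rm tot}=z_{\rm tot}$. The dual graph of the two-torus is connected, so $\mathbf z'=\mathbf z\cdot da$ for some $H$-valued one-cochain $a$.

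In $\langle W\tau_{\mathbf z'}\rangle$, multiply every edge variable lying above an edge $e$ by $a_e^{-1}$. This preserves Haar measure. It leaves plaquettes not of type $(1,2)$ unchanged, and it turns the twist $\mathbf z'$ into $\mathbf z$. By Stokes' formula it multiplies $W$ by $\chi(z_{\rm in}/z'_{\rm in})$. ∎

**Lemma 5.** Let $\pi$ be charged, of dimension $N$. If $R,S\ge3$ and $L_1=L_2=\ell\ge2\max(R,S)$, then
$$|\langle W_{R,S}\rangle_\Lambda|\le2\,(2N)^{2(R+S)}\,u(\Lambda)^{(R-2)(S-2)/\ell^2}.$$

*Proof.* Let $I$ be the set of the $(R-2)(S-2)$ inside cells that do not touch the loop. Let $I'$ be a set of equally many outside cells. Choose $c\in I$ and $c'\in I'$. By Lemma 4 there is a function $\Psi$ such that
$$\langle WP_cP_{c'}\rangle=\iint\chi(z)^{-1}\Psi(zz')\,dz\,dz'=0 .$$

A product of independent Haar elements is Haar distributed. So Lemma 4 lets us replace, inside these expectations, a nonempty product of $P$'s on one side of the loop by a single $P$. Expanding $\prod(1-P)$ shows that the same holds for $Q$'s. Since $1=Q_c+P_cQ_{c'}+P_cP_{c'}$, we get
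$$\langle W\rangle=\Big\langle W\prod_{b\in I}Q_b\Big\rangle+\Big\langle WP_c\prod_{b\in I'}Q_b\Big\rangle.\tag{3.1}$$
Likewise, with products over all cells, $\langle\prod_bQ_b\rangle=u$ and $\langle\prod_bP_b\rangle=1-u$.

The measure is reflection positive in coordinate hyperplanes through sites. Indeed, given the edges in two antipodal hyperplanes, the two halves are independent and have mirror-image laws. The chessboard estimate [FILS, Theorem 4.1] therefore applies. It states that for bounded real functions $f_b$ of the edges above the closed cells $b$,
$$\Big|\Big\langle\prod_bf_b\Big\rangle\Big|\le\prod_b\|f_b\|_{\rm ch},\qquad\|f\|_{\rm ch}=\Big\langle\prod_{b'}f^{(b')}\Big\rangle^{1/\ell^2},$$
where $f^{(b')}$ is the copy of $f$ carried to $b'$ by successive reflections.

A reflection sends $\tau_z$ to $\tau_{z^{-1}}$, so it sends $P$ to $P$ and $Q$ to $Q$. Thus $\|Q_b\|_{\rm ch}=u^{1/\ell^2}$ and $\|P_b\|_{\rm ch}\le1$.

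Expand $W$ in the real and imaginary parts of matrix entries. This gives at most $(2N)^{2(R+S)}$ terms. Each is a coefficient of modulus at most one times a product of real one-edge functions bounded by one. Assign each edge to its adjacent inside cell, which lies in neither $I$ nor $I'$. Now apply the chessboard estimate to both terms of (3.1). ∎

## 4. From one scale to all scales

**Lemma 6.** Let $K=2^{4d}$. If $K\delta(L)\le1$, then $K\delta(2L)\le(K\delta(L))^2$.

*Proof.* By (2.2) and $r(2n)\le r(n)^2$, whenever $D_i(\Lambda)\le\frac12$ we have
$$D_i(\Lambda^{(i)})\le2\big(e^{D_i(\Lambda)}-1\big)^2\le4D_i(\Lambda)^2.\tag{4.1}$$
Let $M_i$ have its first $i$ sides equal to $4L$ and the others equal to $2L$. Put $x_i=(4L)^d(\varphi(L)-\varphi(M_i))$. Then $x_0=2^d\delta(L)\le1/(4d)$ and $x_d-x_0=\delta(2L)$.

Let $M'$ be $M_{i-1}$ with its $i$-th side halved, and put $v=|M_{i-1}|/(4L)^d\le\frac12$. By (2.1), $\varphi(M')\le\varphi(L)$, so $D_i(M')\le vx_{i-1}$. If $x_{i-1}\le1$, then (4.1) gives
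$$x_i-x_{i-1}=\frac{D_i(M_{i-1})}{2v}\le2vx_{i-1}^2\le x_{i-1}^2 .$$
By induction, $x_i\le x_0+4ix_0^2\le2x_0$. Hence $\delta(2L)\le4d\,4^d\delta(L)^2\le K\delta(L)^2$. ∎

From here through Section 6, assume the hypothesis of Theorem 2. Put
$$\eta=\varepsilon^{2/5}\le2^{-8d},\qquad\ell_k=2^kL .$$
Let $\mathcal C_k$ be the set of tori with all sides in $[\ell_k,2^{k+3}\ell_k]$.

**Lemma 7.** If $\Lambda\in\mathcal C_k$, then $F(\Lambda)\le K^{-1}\eta^{2^k}$, and $r_i(\Lambda)\le\eta^{2^k}$ for every $i$.

*Proof.* We have $K\delta(L)\le\eta^2$, so Lemma 6 gives $K\delta(\ell_j)\le\eta^{2^{j+1}}$. Thus
$$\varphi(\ell_k)-f=\sum_{j\ge k}\frac{\delta(\ell_j)}{\ell_{j+1}^d}\le\frac{\eta^{2^{k+1}}}{K\ell_k^d}.$$
By (2.1), $F(\Lambda)\le K^{-1}2^{(k+3)d}\eta^{2^{k+1}}$. Since $k+3\le3\cdot2^k$, this is at most $K^{-1}\eta^{2^k}$. Finally, (2.2) gives $r_i\le e^{2F}-1\le\eta^{2^k}$. ∎

## 5. The flux weight decays with the area

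Doubling side $1$ or side $2$ essentially squares $u$, so doubling both raises it to the fourth power. Enlarging a transverse side costs a constant factor and an additive error. That error is exponentially small in the *transverse* length. We therefore let the transverse sides grow like the area $L_1L_2$.

**Lemma 8.** We have $0<Z_z\le Z$. For $i\in\{1,2\}$,
$$u(\Lambda)\le r_i(\Lambda),\qquad u(\Lambda^{(i)})\le(1+r_i(\Lambda))^2\,u(\Lambda)^2 .$$

*Proof.* By symmetry, take $i=1$. Let $C_z$ be the unitary operator induced by multiplying by $z$ all slice edges from $x_2=0$ to $x_2=1$.

This map preserves $A(U)$, and it preserves $T(U,V)$ when applied to both arguments. So $C_z$ commutes with $T$ and fixes the positive top eigenfunction. Applying the map to one argument only produces the twist. Hence, up to replacing $z$ by $z^{-1}$,
$$Z_z=\operatorname{Tr}(C_zT^{L_1})\le Z .\tag{5.1}$$

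The operator $\int_HC_z\,dz$ is an orthogonal projection commuting with $T$. In a joint eigenbasis, $u=\sum_{j\in\mathcal J}w_j$ for a set $\mathcal J$ that omits $0$ and does not depend on $L_1$. Therefore $u\le1-w_0\le r_1$, and
$$u(\Lambda^{(1)})=\frac{\sum_{j\in\mathcal J}w_j^2}{\sum_jw_j^2}\le\frac{u(\Lambda)^2}{w_0^2}.\qquad∎$$

**Lemma 9.** Vary only a side $L_i$ with $i\ge3$. For $n\ge8$ divisible by $4$,
$$u(4n)\le7u(n)+6r(n/2).$$

*Proof.* The twisted plaquettes lie within the slices perpendicular to $i$, in the same position in each slice. So $Z_z(n)=\operatorname{Tr}T_z^n$, where the self-adjoint operator $T_z$ is obtained from $T$ by twisting $A$.

The exponents $n/2$, $n$ and $4n$ are even, and $n=\frac67\cdot\frac n2+\frac17\cdot4n$. Hölder's inequality and Lemma 8 give
$$Z_z(n)^7\le Z_z(n/2)^6Z_z(4n)\le Z(n/2)^6Z_z(4n).$$
Put $\rho=Z_z/Z\in(0,1]$ and use $Z(n)=\lambda_0^n(1+r(n))$. The powers of $\lambda_0$ cancel, so
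$$\rho(4n)\ge\rho(n)^7\frac{(1+r(n))^7}{(1+r(n/2))^6(1+r(4n))}\ge\frac{\rho(n)^7}{(1+r(n/2))^6}.$$
Thus $1-\rho(4n)\le7(1-\rho(n))+6r(n/2)$. Integrate over $z$. ∎

Note that no gap for the twisted operator $T_z$ was needed.

**Proposition 10.** Let $n_k=2^{k+1}\ell_k$, and let $\Lambda_k$ have sides $(\ell_k,\ell_k,n_k,\dots,n_k)$. Then $u(\Lambda_k)\le e^{-\sigma\ell_k^2}$, with $\sigma$ as in Theorem 2.

*Proof.* We pass from $\Lambda_k$ to $\Lambda_{k+1}$ by first quadrupling the sides $3,\dots,d$ in turn, and then doubling sides $1$ and $2$. Every torus used lies in $\mathcal C_k$.

At each transverse step, Lemma 7 gives
$$r(n_k/2)=r(2^k\ell_k)\le r(\ell_k)^{2^k}\le\eta^{4^k}.$$
By Lemma 9, each such step multiplies $u+\eta^{4^k}$ by at most $7$. By Lemmas 7 and 8, each of the last two steps replaces $u$ by at most $2u^2$.

Put $y_k=u(\Lambda_k)+\eta^{4^k}$ and $B=16^{d-1}$. We have shown that
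$$y_{k+1}\le\big(8\cdot7^{4(d-2)}+1\big)y_k^4\le B^3y_k^4 .$$
Lemmas 7 and 8 also give $y_0\le2\eta$. Since $2B\le\eta^{-1/2}$, iteration yields
$$y_k\le(2B\eta)^{4^k}\le\eta^{4^k/2}=\varepsilon^{4^k/5}=e^{-\sigma\ell_k^2}.\qquad∎$$

## 6. Proof of Theorem 2

**Convergence.** Let $|O|\le1$, with $O$ supported in a cube of side $\ell_k$. Let $\mathcal C_k'$ consist of the tori in $\mathcal C_k$ whose sides are all at least $2\ell_k$. For $\Lambda\in\mathcal C'_k$, apply (2.4) with $a=\ell_k$ to get
$$\big|\langle O\rangle_\Lambda-\widehat O_{00}/\lambda_0^{a}\big|\le r(L_i)+r(L_i-a)\le2\eta^{2^k}.\tag{6.1}$$
The subtracted term does not depend on $L_i$. Changing one side at a time, we see that expectations on any two tori in $\mathcal C'_k$ differ by at most $4d\eta^{2^k}$.

The cubic torus of side $4\ell_k$ lies in both $\mathcal C_k'$ and $\mathcal C_{k+1}'$. So there is a limit $\mu$ with
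$$|\langle O\rangle_\Lambda-\mu(O)|\le8d\,\eta^{2^k}\qquad(\Lambda\in\mathcal C_k').\tag{6.2}$$
These classes contain all large cubic tori, and $\Lambda_{k+1}\in\mathcal C_k'$. The limit is a Gibbs measure invariant under all lattice symmetries.

**Gap.** Take the cubic torus of side $2\ell_k$ and send the side perpendicular to the separating slab to infinity. By (2.4), the limiting covariance is at most
$$\|O\|_\infty\|O'\|_\infty\max_{j\ge1}|\lambda_j/\lambda_0|^t .$$
By Lemma 7, $|\lambda_j/\lambda_0|\le r(\ell_k)^{1/\ell_k}\le\eta^{1/L}=e^{-m}$. Let $k\to\infty$, using (6.1) and (6.2).

**Area law.** Apply Lemma 5 on $\Lambda_k$, insert Proposition 10, and let $k\to\infty$. This gives
$$|\mu(W_{R,S})|\le2(2N)^{2(R+S)}e^{-\sigma(R-2)(S-2)}\qquad(R,S\ge3).\tag{6.3}$$

To remove the perimeter terms, take any rectangle and place a side of length $S$ in the plane of a reflection $\vartheta$. Write $W_{R,S}=N^{-1}\operatorname{tr}(YY')$, where $Y'$ is the holonomy of that side in the representation $\pi$, and $Y$ is that of the other three sides. The matrix $Y'$ is unitary and fixed by $\vartheta$. The Schwarz inequality of reflection positivity therefore gives
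$$|\mu(W_{R,S})|^2\le\mu\big(N^{-1}\operatorname{tr}\,Y(Y\circ\vartheta)^*\big)=\mu(W_{2R,S}).$$
Iterating in both directions, we get $|\mu(W_{R,S})|\le|\mu(W_{2^jR,2^jS})|^{4^{-j}}$. Insert (6.3) and let $j\to\infty$ to obtain $|\mu(W_{R,S})|\le e^{-\sigma RS}$.

**Uniqueness.** Let $\nu$ be a translation-invariant Gibbs measure and $O$ a bounded real local observable. Put $\ell=\ell_k$. Let $\bar O$ be the average of the translates of $O$ supported in $[0,\ell]^d$.

Let $X$ be the sum of the $2^d$ images of $|\bar O-\mu(O)|$ under the coordinate reflections of this cube. Then $X$ is bounded uniformly in $k$, and $|\nu(O)-\mu(O)|\le\nu(X)$. The gap gives $\mu(X)\to0$ as $k\to\infty$, and then (6.2) gives $\langle X\rangle_{2\ell}\to0$.

Tile a torus whose sides are multiples of $2\ell$ by cubes of side $\ell$. Let $Z^X$ be the partition function with an extra factor $e^X$ for each cube. Its $\ell$-step transfer operators are symmetric, so (2.1) holds for $Z^X$ too.

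On the interior edges of a box of side $M\in2\ell\mathbb N$, the densities of $\nu$ and of the periodic measure differ by a factor $e^{O(M^{d-1})}$. Jensen's inequality gives
$$(M/\ell)^d\,\nu(X)\le\log Z^X(M)-\log Z(M)+O(M^{d-1}).$$
Apply (2.1) to $Z^X$ and let $M\to\infty$. We obtain
$$2^d\nu(X)\le F(2\ell)+\log\Big\langle\exp\sum_{\text{cubes}}X\Big\rangle_{2\ell}.$$
The sum has $2^d$ terms, so the right side tends to zero as $k\to\infty$. Hence $\nu=\mu$. ∎

## 7. Proof of Theorem 1

**Lemma 11.** Let $L\ge8$ be divisible by $4$, and let $\Lambda\in\mathcal T_L$ have $L_i=L$. Let $O=h(U_p)$, where $h$ is an action. Then
$$|\langle O\rangle_\Lambda-\langle O\rangle_{\Lambda^{(i)}}|\le e^{D_i(\Lambda)/4}\,\Gamma_L(s;h)^{1/2}.$$

*Proof.* Translate $p$ into the slab $0\le x_i\le2$. In a real eigenbasis of $T$, put $o_j=\widehat O_{jj}/\lambda_j^2$, omitting zero eigenvalues. By (2.4),
$$\bar o:=\langle O\rangle_\Lambda=\sum_jw_jo_j,\qquad\langle O\rangle_{\Lambda^{(i)}}=\frac{\sum_jw_j^2o_j}{\sum_jw_j^2}.$$

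Let $q$ be the image of $p$ under $x_i\mapsto L/2+2-x_i$, and put $O'=h(U_q)$. Then $\operatorname{dist}(p,q)\ge L/2-2\ge L/4$. The kernel of $O'$ is the transpose of $\widehat O$, and $\langle O'\rangle_\Lambda=\bar o$. Since $a=L/2-2$ is even and positive,
$$\langle OO'\rangle_\Lambda=\frac1Z\sum_{j,k}\widehat O_{jk}^{\,2}\lambda_j^a\lambda_k^a\ \ge\ \frac1Z\sum_j\widehat O_{jj}^{\,2}\lambda_j^{L-4}=\sum_jw_jo_j^2 .$$
Thus $\sum_jw_j(o_j-\bar o)^2\le\Gamma_L(s;h)$. By Cauchy–Schwarz,
$$\frac{\big|\sum_jw_j^2(o_j-\bar o)\big|}{\sum_jw_j^2}\le\frac{(\sum_jw_j^3)^{1/2}}{\sum_jw_j^2}\,\Gamma_L(s;h)^{1/2}.$$
Finally, $\sum w_j^3\le(\sum w_j^2)^{3/2}$, so the prefactor is at most $e^{D_i(\Lambda)/4}$. ∎

To prove Theorem 1, let $D(t)=D_i(\Xi_{i-1})$ for the action $s_t$. Let $N_i=\binom d22^iL^d$ be the number of plaquettes of $\Xi_i$, and let $\mathcal I$ be the integral in the theorem.

We have $\frac d{dt}\log Z=\sum_p\langle\dot s_t(U_p)\rangle$. Translation invariance and Lemma 11 therefore give
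$$|D'(t)|\le N_i\,e^{D(t)/4}\,\Gamma_L(s_t;\dot s_t)^{1/2}.$$
Since $D(0)=0$, integration gives $e^{-D(1)/4}\ge1-N_i\mathcal I/4$. The hypothesis implies $N_i\mathcal I\le1$, so $D(1)\le2N_i\mathcal I$. By (2.3),
$$\delta(L)\le d^2(d-1)2^dL^d\,\mathcal I\le8^dL^d\,\mathcal I\le2^{-20d}.$$
Theorem 2 now applies. ∎

## 8. Proof of Theorem 3

### Parts (a) and (b)

In case (a), take $H$ trivial, so that $u=0$ and $b_L^H=b_L$.

In case (b), we first show that clustering of $J$ removes the flux. By (5.1),
$$\rho(t):=Z_{z(t)}/Z=\sum_jw_je^{\mathrm iq_jt}$$
with integers $q_j$, and $u=\sum_{q_j\ne0}w_j$. Since $\rho$ is a smooth characteristic function, $u\le\sum w_jq_j^2=-\rho''(0)$.

Take cells $c,c'$ that differ by a translation of length $L/2$ along an axis. Lemma 4 with $W=1$ gives
$$\rho(t+t')=\langle\tau_{z(t)}(c)\,\tau_{z(t')}(c')\rangle .$$
Differentiate in $t$ and $t'$ at zero. We have $\langle J(U_p)\rangle=0$, because $J(g^{-1})=-J(g)$ and a reflection reverses $p$. Hence, on every torus in $\mathcal T_L$,
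$$u\le-\sum_{p\in\Sigma_c}\sum_{q\in\Sigma_{c'}}\langle J(U_p)J(U_q)\rangle\le(2L)^{2d-4}\,\Gamma_L(s;J).\tag{8.1}$$
The same bound holds in every coordinate plane. This is the direct lattice analogue of [BCRV, Proposition 4.1].

Now treat both cases together. Fix $\Lambda\in\mathcal T_L$ with $L_i=L$, and put $\mathcal K=T^{L/2}/\sqrt Z$. The two antipodal slices have joint density $\mathcal K(U,V)^2$. Write their common marginal density as $\psi^2$, with $\psi\ge0$. It is invariant under $H^{d-1}$.

Let $\Pi$ be the projection onto $H^{d-1}$-invariant functions. Averaging over $\zeta\in H^{d-1}$, define
$$\mathcal K_0(U,V)=\int\mathcal K(\zeta U,V)\,d\zeta,\qquad\kappa(U,V)=\int\mathcal K(\zeta U,V)^2\,d\zeta .$$
Then $\mathcal K_0\ge0$ is the kernel of $\Pi\mathcal K$, and Jensen's inequality gives $\mathcal K_0^2\le\kappa$. The definition of $b_L^H$ gives $\|\kappa-\psi^2\otimes\psi^2\|_1\le b_L^H$.

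Put
$$u':=\|\kappa-\mathcal K_0^2\|_1=\operatorname{Tr}((1-\Pi)T^L)/Z .$$
Since $\Pi$ is a product of $d-1$ commuting projections, $u'$ is at most the sum of the flux weights in the planes $(i,j)$, $j\ne i$. So $u'=0$ in case (a), and $u'$ is controlled by (8.1) in case (b).

For $x,y\ge0$ we have $(x-y)^2\le|x^2-y^2|$. Therefore $\|\mathcal K_0-\psi\otimes\psi\|_2^2\le b_L^H+u'$. Passing to operator norms,
$$\sqrt{w_0}=\|\mathcal K\|\ge\|\mathcal K_0\|\ge1-(b_L^H+u')^{1/2}.$$
Along the assumed subsequence, $w_0\to1$ uniformly in $\Lambda$ and $i$. By (2.2) and (2.3), $\delta(L)\to0$ along it, and Theorem 2 applies.

### Part (c)

A function is *local at $e$* if it depends only on edges that share a plaquette with $e$. Chatterjee's hypothesis says that in every cube, under every boundary condition, functions bounded by one and local at $e$ and $e'$ have covariance at most $Ce^{-c\operatorname{dist}(e,e')}$ in absolute value. We deduce (a) by the method of Dobrushin and Shlosman [DS]. Constants may change from line to line.

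Changing the boundary condition at one edge $e$ reweights the measure by a function $g$ that is local at $e$ and bounded above and below by positive constants. By hypothesis, this changes the mean of a bounded function local at $e'$ by at most $Ce^{-c\operatorname{dist}(e,e')}$.

Let $B$ be a cube of large side $M$, let $e$ be a boundary edge, and put $a=\lceil\log^2M\rceil$. Choose a subcube $B'\ni e$ of side $a$, each of whose faces either lies in $\partial B$ or is at distance at least $a/3$ from $e$.

Apply the preceding observation in $B'$. The conditional mean of $g$, given all edges not interior to $B'$, then oscillates by at most $Ca^de^{-ca/3}=o(M^{-d})$. So the two measures in $B$, restricted to those edges, differ by $o(M^{-d})$ in total variation. They therefore have a coupling with at most $Ca^d$ expected disagreements. By the triangle inequality, changing $k$ boundary edges costs at most $Cka^d$ expected disagreements.

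Now condition the torus measure on two different values of the slice $E=\{x_i=0\}$. Let $E'$ be the antipodal slice, and put $h_e=\exp(-\operatorname{dist}(e,E')/M)$. Choose a coupling that minimizes $\sum_eh_e\alpha_e$, where $\alpha_e$ is the probability of disagreement at $e$. A minimizer exists by compactness and lower semicontinuity.

Resampling a cube $B$ of side $M$ disjoint from $E$ cannot lower this cost. Hence
$$\sum_{e\in\operatorname{int}B}h_e\alpha_e\le Ca^d\sum_{e\in\partial B}h_e\alpha_e .$$
Sum over all such cubes. An edge farther than $M+1$ from $E$ is interior to at least $(M-1)^d$ of them, and every edge lies on the boundary of at most $CM^{d-1}$ of them.

For a sufficiently large fixed $M$, the edges far from $E$ thus carry at most half of the total cost. It follows that
$$\sum_{e\in E'}\alpha_e\le\sum_{\operatorname{dist}(e,E)\le M+1}h_e\le C_ML^{d-1}e^{-L/(2M)}.$$
So $b_L\to0$, which is (a). ∎
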